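\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,paralist}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{inproof}{\noindent\emph{Proof of Claim.}}{\hfill$\blacksquare$\par\smallskip}
\newcommand{\Hom}[1]{\textup{\textsc{Hom}}$(#1)$}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\mal}{\mathfrak m}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A subexponential dichotomy for all homomorphism problems\\ in induced-minor-free graphs}
\author{Claude}
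\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which homomorphism problems have subexponential algorithms on all classes of graphs that exclude an induced minor. These classes include string graphs and $P_t$-free graphs. The target $H$ may be any finite relational structure, for example a graph or a digraph, and neither lists nor weights are assumed.

The answer depends on a decidable algebraic obstruction, which we call a crossing. If the core of $H$ has no crossing, then on every such class the problem can be solved in time $2^{O(n^{1-\delta}\log n)}$, where $\delta>0$ depends only on the maximum arity. For graphs and digraphs, $\delta=1/4$. Otherwise the problem is NP-complete on $P_t$-free graphs for some $t$, and the ETH rules out time $2^{o(n)}$.

The algorithm rests on a strengthening of the CSP dichotomy theorem of Bulatov and Zhuk. Every target has finitely many algebraic sources of hardness. We show that an instance can be solved in time $n^{O(s)}$ if, for each source separately, the variables affected by it induce components with at most $s$ vertices. The proof does not use the dichotomy theorem, which is the case where there are no such sources.
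\end{abstract}

\section{Introduction}

Suppose that we have to color the vertices of an $n$-vertex graph with a fixed set of colors, subject to constraints on the edges. In planar graphs every problem of this kind can be solved in time $2^{O(\sqrt n)}$, since these graphs have small separators. In classes that contain dense graphs, the answer depends on the constraints.

Two such classes have received particular attention: \emph{string graphs}, the intersection graphs of curves in the plane, and \emph{$P_t$-free graphs}, which have no induced path on $t$ vertices. Both exclude an \emph{induced minor}, that is, some fixed graph cannot be obtained from their members by deleting vertices and contracting edges. For string graphs we may take $K_5$ with every edge subdivided once, and for $P_t$-free graphs we may take $P_t$. Lee's separator theorem for string graphs~\cite{Lee} extends to all such classes; see also~\cite{DRSW}.

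\begin{theorem}[Korhonen, Lokshtanov~\cite{KL}]\label{thm:sep}
Fix a graph $F$. Every $F$-induced-minor-free graph with $n$ vertices and $m$ edges has a set of $O(\sqrt m+1)$ vertices whose removal leaves components with at most $2n/3$ vertices each.
\end{theorem}

A separator of this size is useful only after the dense parts of the graph have been dealt with. Fox and Pach~\cite{FP} did this for \textsc{Independent Set} in string graphs, by branching. Bonnet and Rz\k{a}\.zewski~\cite{BR} did it for \textsc{3-Coloring}, and proved that under the Exponential Time Hypothesis (ETH) \textsc{4-Coloring} has no $2^{o(n)}$ algorithm in string graphs.

Okrasa and Rz\k{a}\.zewski~\cite{OR20} proposed to explain such differences by dichotomy theorems for homomorphisms to a fixed graph $H$. They settled the version with vertex and edge weights, which is subexponential exactly when no two vertices of $H$ share two neighbors. This holds for string graphs and, using~\cite{Gro}, for $P_t$-free graphs. They asked for dichotomies for list homomorphisms and for plain homomorphisms. The list version for undirected graphs was later settled in $P_t$-free graphs~\cite{OR21} and in string graphs~\cite{KOR}, by decomposing the target in a way that depends on the presence of lists.

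We give a dichotomy for every finite target, with or without lists, with respect to the family of all induced-minor-free classes.

\paragraph*{Homomorphisms to relational structures.}
A \emph{structure} $H$ is a finite set $V(H)$ with finitely many relations. An instance of \Hom{H} has $n$ variables and a set of constraints $R(v_1,\dots,v_j)$, where $R$ is a relation of $H$. We ask for an assignment of elements of $V(H)$ to the variables that satisfies all constraints. In the \emph{graph of the instance}, two variables are adjacent if they occur in a common constraint. When $H$ is a graph, this is the usual input graph. We may always replace $H$ by its \emph{core}, a homomorphically equivalent structure all of whose endomorphisms are automorphisms.

A \emph{term} is an idempotent polymorphism of $H$. This is an operation $f\colon V(H)^k\to V(H)$ with $f(x,\dots,x)=x$ that preserves the relations of $H$ when applied coordinatewise. A relation is \emph{invariant} if all terms preserve it. A \emph{type} is a map $\xi$ that assigns to every term one of its argument positions, so that the $i$-th projection gets position $i$ and
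\[
\xi\bigl(f(g_1,\dots,g_k)\bigr)=\xi(g_{\xi(f)})
\]
for all terms $f$ and all terms $g_1,\dots,g_k$ of a common arity. In other words, a type is a clone homomorphism to the projections. A nonempty invariant relation $P$ \emph{carries} $\xi$ if $\xi(f)=\xi(g)$ whenever the terms $f$ and $g$ act identically on $P$.

A core with a type gives an NP-complete problem~\cite{BJK}. The CSP dichotomy theorem of Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk20} says that a core without types gives a problem in P. So types are the sources of hardness, and a structure may have several of them.

We say that $H$ has a \emph{crossing} if some relation of $H$, after a permutation of its coordinates, contains a product $P\times P'$ of two invariant relations that carry a common type.

\begin{theorem}\label{thm:main}
Let $H$ be a fixed core whose relations have arity at most $r$, where $r\geq2$.
\begin{compactenum}[(a)]
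\item If $H$ has no crossing, then for every fixed graph $F$ the problem \Hom{H} can be solved in time $2^{O(n^{1-\delta}\log n)}$ on $F$-induced-minor-free graphs. Here $\delta>0$ depends only on $r$, and $\delta=1/4$ for $r=2$.
\item Otherwise there is $t$ such that \Hom{H} is NP-complete on $P_t$-free graphs, and has no $2^{o(n)}$ algorithm on them unless the ETH fails.
\end{compactenum}
Given $H$, one can decide which case holds.
\end{theorem}

For example, the terms of $K_q$ with $q\geq3$ are the projections. There is one type, carried by every set of at least two colors, and a crossing exists exactly when $q\geq4$. In general it matters that the two types are equal. Take two disjoint triangles $T_1,T_2$, and add the unary relations $T_1,T_2$ and the binary relation $T_1\times T_2$. Both sides of this product are hard, but they carry different types, and there is no crossing.

Part (a) applies to string graphs. Part (b) is not claimed for string graphs, since its constant-size gadgets need not have a representation by curves. Also, the faster algorithms cited above remain preferable for the targets that they cover.

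\paragraph*{Instances with small hard components.}
Suppose that every variable $v$ has an invariant list $L(v)\subseteq V(H)$ of allowed values. Let $V_\xi$ be the set of variables whose lists carry $\xi$. If there is no crossing, branching makes each set $V_\xi$ induce small components. The graph may still be dense, and the components for different types may overlap and form an expander. The main work is to solve such instances.

\begin{theorem}\label{thm:islands}
Let $H$ be a fixed structure. Consider an instance of \Hom{H} with graph $G$ and invariant lists, and an integer $s\geq1$. If, for every type $\xi$, every component of $G[V_\xi]$ has at most $s$ vertices, then the instance can be solved in time $n^{O(s)}$.
\end{theorem}

No other assumption on $G$ is made. When $H$ has no types, this is the algorithmic half of the CSP dichotomy theorem, and no novelty is claimed for that case. A new proof of it was recently given by Zhuk~\cite{Zhuk26}, who also points to other announcements, including a simple algorithm by Anthropic. We have not compared those arguments with ours in detail.

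Our proof borrows several ideas. The induction modulo a minimal congruence, the case distinction by its centralizer, and the grouping of variables into strands follow Bulatov~\cite{Bul}. Bridges and the joint use of absorbing and projective subalgebras come from Zhuk~\cite{Zhuk20,Zhuk21}; projective subalgebras are the cube term blockers of~\cite{MMM}. Section~\ref{sec:atoms} adapts the absorption theorem of Barto and Kozik~\cite{BK}. The step that handles types is Lemma~\ref{lem:local}. It shows that an obstruction caused by hardness involves only one type, and only one component of that type.

\paragraph*{Representation and robust algorithms.}
The algorithm of Theorem~\ref{thm:main} needs neither a geometric representation nor the graph $F$. Its answer is correct on every input. The excluded induced minor is used only to bound the running time.

\section{Homomorphism problem}

In this section we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:islands}. We first fix some notation.

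An \emph{algebra} is a finite nonempty set on which the terms act, obtained from $V(H)$ by taking products, subalgebras (nonempty invariant subsets) and quotients. We write $B\leq A$ if $B$ is a subalgebra of $A$, and $\langle X\rangle$ for the subalgebra generated by $X$. A \emph{congruence} is an invariant equivalence relation. The smallest and largest congruences are denoted by $0$ and $1$. A subalgebra of a product is \emph{subdirect} if it projects onto every factor.

Since terms are idempotent, singletons and congruence classes are subalgebras. More generally, a relation defined from invariant relations using conjunction, existential quantification and constants is invariant. The transitive closure of a reflexive symmetric invariant relation is a congruence.

The definition of carrying a type applies to every algebra. If a subalgebra or a quotient of $A$ carries $\xi$, then so does $A$. A one-element algebra carries no type. Substituting $x$ at position $i$ of a term $f$, and $y$ elsewhere, gives a binary term $f'$ with $\xi(f')=1$ if and only if $\xi(f)=i$. Thus a type is determined by its values on binary terms, and there are finitely many types. For the same reason, binary terms suffice in the definition of carrying.

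\subsection{Algorithm}

We need the sparsification lemma of Impagliazzo, Paturi and Zane~\cite{IPZ} with a parameter that grows with the input, so we include their argument. A set is \emph{independent} in a family of sets if it contains no member of the family.

\begin{lemma}\label{lem:sparse}
Fix $r\geq2$. Let $\cF$ be a family of nonempty sets of size at most $r$ on $\nu$ elements, and let $1\leq d\leq\nu$ be an integer. In time $\nu^{O(\nu/d)}$ we can list families $\cG$ of nonempty sets of size at most $r$ such that
\begin{compactenum}[(a)]
\item for each listed $\cG$, every member of $\cF$ contains a member of $\cG$,
\item for each listed $\cG$, every element lies in $O(d^{2^{r-2}})$ members of $\cG$,
\item every set independent in $\cF$ is independent in some listed $\cG$.
\end{compactenum}
\end{lemma}

\begin{proof}
Put $\tau_0=1$, and for $i\geq 1$ put $\beta_i=2\tau_{i-1}(1+\beta_1+\dots+\beta_{i-1})$ and $\tau_i=d\beta_i$. Then $\tau_i=O(d^{2^{i-1}})$. We start from $\cF$ and always keep only the inclusion-minimal members. Call $(T,j)$ \emph{heavy} if $1\leq|T|<j$ and more than $\tau_{j-|T|}$ members of size $j$ contain $T$. If there is no heavy pair, we output the family, and (b) holds.

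Otherwise we choose a heavy pair with the smallest $j$ and, subject to this, the largest $|T|$. In the first branch we add $T$. In the second we choose $\tau_{j-|T|}$ members $X\supseteq T$ of size $j$ and add the sets $X\setminus T$. An independent set stays independent in the first branch if it does not contain $T$, and in the second if it does. So (a) and (c) hold.

Consider one path of the recursion. No set is added twice, so its length is at most $(\nu+1)^r$. Just after sets of size $i$ are added, every element $x$ lies in at most $2\tau_{i-1}$ members of size $i$. This is clear for $i=1$. For $i\geq2$, at most $\tau_{i-1}$ of these members are old, as $(\{x\},i)$ was not heavy. At most $\tau_{i-1}$ are new: in the second branch this holds because $(T\cup\{x\},j)$ was not heavy for $x\notin T$.

An added set of size $i$ either survives, or is removed when a smaller set is added. Hence the number $b_i$ of added sets of size $i$ satisfies $b_i\leq2\tau_{i-1}(\nu+b_1+\dots+b_{i-1})$, and so $b_i\leq\beta_i\nu$. The second branch is therefore taken at most $\sum_i b_i/\tau_i\leq r\nu/d$ times. The recursion has $\nu^{O(\nu/d)}$ leaves.
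\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(a)]
Let $V$ be the set of variables and $G$ the graph of the instance. We view partial assignments as subsets of $V\times V(H)$. Let $\cF$ contain, for every constraint, all assignments to its variables that violate it. Apply Lemma~\ref{lem:sparse}, with $d$ to be chosen later, and process each family $\cG$ as follows.

Let $\Gamma$ be the graph on $V$ in which two variables are adjacent if some member of $\cG$ mentions both. Consider a constraint with variable set $e$. For every component $J$ of $\Gamma[e]$, let $P_J$ be the set of assignments to $J$ that are independent in $\cG$. Let $L(v)$ be the intersection of the sets $\pr_v\langle P_J\rangle$ over all constraints and all their components $J\ni v$, or $V(H)$ if there are none. We discard $\cG$ if some $P_J$ or some list is empty. The lists are invariant, and every solution independent in $\cG$ respects them. So it is enough to solve the original constraints with each of these systems of lists.

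\begin{claim}
For every type $\xi$, the graph $G[V_\xi]$ has maximum degree $O(d^c)$, where $c=(r-1)2^{r-2}$.
\end{claim}
\begin{inproof}
Fix a constraint with relation $R$ and variable set $e$. An assignment that violates it contains a member of $\cG$, whose variables lie in one component of $\Gamma[e]$. So all assignments in $\prod_JP_J$ satisfy the constraint. If we fix the values outside one component, the satisfying assignments to that component form an invariant set. Enlarging one factor at a time, we see that all of $\prod_J\langle P_J\rangle$ satisfies the constraint.

Suppose that $u,v\in e\cap V_\xi$ lie in different components, and let $J$ be the one containing $u$. Then $\langle P_J\rangle$ and $\prod_{J'\neq J}\langle P_{J'}\rangle$ both carry $\xi$, because their projections contain $L(u)$ and $L(v)$, respectively. After repeating the coordinates of repeated variables, they form a crossing in $R$, a contradiction. Thus neighbors in $G[V_\xi]$ are at distance at most $r-1$ in $\Gamma$. The claim follows from Lemma~\ref{lem:sparse}~(b).
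\end{inproof}

Put $s=d^{c+2}$. As long as $G[V_\xi]$ has a component with $p>s$ vertices, we can split it by deleting $O(\sqrt{d^cp})$ vertices, by Theorem~\ref{thm:sep}. Charge $O(\sqrt{d^c/p})$ to each vertex of the component. The sizes $p$ for which a fixed vertex is charged decrease geometrically. So we delete $O(n\sqrt{d^c/s})=O(n/d)$ vertices in total.

For every type $\xi$ we find, by exhaustive search, a smallest set whose deletion from $G[V_\xi]$ leaves components with at most $s$ vertices. We then guess the values of all deleted variables. Both steps take time $n^{O(n/d)}$. The guessed variables now have singleton lists, which carry no type, so Theorem~\ref{thm:islands} applies. The total time is $n^{O(n/d+s)}$. Choosing $d=\lceil n^{1/(c+3)}\rceil$ gives the bound with $\delta=1/(c+3)$. For $r=2$ we have $c=1$.
\end{proof}

\subsection{Hardness results}

The following standard fact says that an algebra carrying a type stores a bit on which the terms act as projections.

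\begin{lemma}\label{lem:bit}
If an algebra $P$ carries $\xi$, then there are $E\leq P$ and a surjection $\varphi\colon E\to\{0,1\}$ such that $\varphi(f(x_1,\dots,x_k))=\varphi(x_{\xi(f)})$ for all terms $f$ and all $x_1,\dots,x_k\in E$.
\end{lemma}

\begin{proof}
The actions of the binary terms on $P$ form a subalgebra of $P^{P\times P}$. On it, the map $f\mapsto\xi(f)-1$ is well defined and has the required property. Take the least $q$ for which some $E\leq P^q$ has such a map $\varphi$, and suppose that $q>1$. If $\varphi$ is not constant on some fiber of the first projection, this fiber gives an example in $P^{q-1}$. Otherwise $\varphi$ depends only on the first coordinate, and gives an example in $P$. So $q=1$.
\end{proof}

The algebra $V(H)$ carries every type. Hence every type comes from a two-element quotient of a subalgebra of $V(H)$ on which all terms act as projections. The latter condition holds exactly when the relation ``exactly one of three bits is $1$'' is invariant on the quotient. Invariance of a relation with $k$ tuples can be tested on the $k$-ary terms. So we can list all types, and by inspecting binary terms we can test which relations carry them. This proves the last sentence of Theorem~\ref{thm:main}.

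\begin{proof}[Proof of Theorem~\ref{thm:main}~(b)]
Let $R\supseteq P\times P'$ be a crossing with common type $\xi$. Let $(E,\varphi)$ and $(E',\varphi')$ be given by Lemma~\ref{lem:bit} for $P$ and $P'$. The relations
\begin{align*}
\mathrm{Eq}&=\{(x,y)\in E\times E':\varphi(x)=\varphi'(y)\},\\
\mathrm{One}&=\{(x_1,x_2,x_3)\in E^3:\varphi(x_1)+\varphi(x_2)+\varphi(x_3)=1\}
\end{align*}
are invariant, since every term copies all the bits from the same argument. By the Galois correspondence of~\cite{BKKR,Gei}, each of them is defined by a \emph{gadget}: an existentially quantified conjunction of relations of $H$, equalities, and conditions $z\in\{a\}$ with $a\in V(H)$.

We reduce from \textsc{Positive 1-in-3-Sat}. It is NP-complete, and under the ETH it has no algorithm that is subexponential in the total number of variables and clauses~\cite{Sch,IPZ}. We assume that every variable occurs in a clause.

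As in~\cite{OR20}, we start from a grid. For every variable $u$ we create a \emph{column} $y_u$, a tuple of new variables whose length is the arity of $P'$. For every clause $c$ and $i\in\{1,2,3\}$ we create a \emph{row} $x_{c,i}$, whose length is the arity of $P$. We impose $R(x,y)$ for every row $x$ and every column $y$. If $u$ is the $i$-th variable of $c$, we add a gadget for $\mathrm{Eq}(x_{c,i},y_u)$. For every clause $c$ we add a gadget for $\mathrm{One}(x_{c,1},x_{c,2},x_{c,3})$. Finally, we add one copy of $H$, and replace each condition $z\in\{a\}$ by an equality between $z$ and the copy of $a$.

Let $G_0$ be the graph of this system, where equalities also count as edges. Identifying equal variables gives an instance of \Hom{H}, whose graph $G$ arises from $G_0$ by contracting edges. Its number of variables is linear in the size of the formula.

Given a satisfying assignment, choose for all rows and columns elements of $E$ and $E'$ with the corresponding bits, and map the copy of $H$ identically. All gadgets can be satisfied, and the constraints $R$ hold because $E\times E'\subseteq R$. Conversely, a solution restricts to an automorphism on the copy of $H$, as $H$ is a core. After composing with its inverse, all gadgets have their intended meaning. The bits $\varphi'(y_u)$ then satisfy the formula.

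It remains to bound the length of induced paths. Contractions do not create longer induced paths, and the copy of $H$ has constant size. So it suffices to consider an induced path of $G_0$ that avoids this copy. Let $X$ and $Y$ be the sets of variables in rows and in columns. They are complete to each other. If the path meets $X$, it therefore has at most two vertices in $Y$. Each of the at most three remaining pieces lies within the three rows and four gadgets of one clause. If the path avoids $X$, it meets at most one column, and each piece outside that column lies in one gadget. In both cases its length is bounded in terms of $H$.
\end{proof}

\section{Instances with small hard components}

We now prove Theorem~\ref{thm:islands}. The recursion will create constraints of large arity, so we solve a more general problem.

A \emph{sort} is a quotient of a subalgebra of $V(H)$. Up to isomorphism there are finitely many sorts, and they are closed under subalgebras and quotients. An \emph{oracle instance} consists of a set $V$ of $n$ variables, a sort $A_v$ for every $v\in V$, and invariant relations $R_1,\dots,R_m\subseteq\prod_{v\in V}A_v$, called constraints. Each $R_i$ is given by a \emph{list oracle}, which receives subalgebras $L_v\leq A_v$ and tells whether $R_i$ meets $\prod_vL_v$. We ask whether $\bigcap_iR_i\neq\emptyset$. A relation on a subset of $V$ is identified with the relation on $V$ that leaves the other coordinates free.

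A \emph{mixer} is a family $(f_v)_{v\in V}$ of binary terms. It \emph{preserves} $R$ if $(f_v(x_v,y_v))_v\in R$ for all $x,y\in R$. A family of relations has \emph{spread at most $s$} if the following holds for every type $\xi$. In every set of more than $s$ variables whose sorts carry $\xi$, there are $u$ and $w$ such that some mixer preserving all the relations has $\xi(f_u)\neq\xi(f_w)$.

Preservation by a mixer is inherited by intersections, by restrictions to products of subalgebras, and by images and preimages under coordinatewise quotient maps, including projections. Smaller sorts carry no new types. So these operations do not increase the spread. All relations and instances built by our algorithm arise in this way.

\begin{theorem}\label{thm:oracle}
For fixed $H$, an oracle instance whose constraints have spread at most a given $s\geq1$ can be solved with $(m+(n+1)^s)^{O(1)}$ steps and oracle calls.
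\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:islands} from Theorem~\ref{thm:oracle}]
Fix a type $\xi$. We first find binary terms $f,g$ with $\xi(f)=1$ and $\xi(g)=2$ that agree on every sort not carrying $\xi$. Start with the two projections, and treat these sorts one by one. For the next sort $A$ there are binary terms $f',g'$ that agree on $A$, with $\xi(f')=1$ and $\xi(g')=2$. Replace $f,g$ by $f'(f,g)$ and $g'(f,g)$. The new terms have the same values of $\xi$ and agree on $A$. By idempotence, they also agree wherever $f$ and $g$ did.

Take the lists as sorts, and let $K$ be a component of $G[V_\xi]$. Consider the mixer that uses $f$ on $K$ and $g$ elsewhere. The variables of a constraint form a clique. If this clique meets $K$, then its vertices outside $K$ are not in $V_\xi$, so the mixer acts on the constraint as $f$. Otherwise it acts as $g$. Thus the mixer preserves all constraints. Any set of more than $s$ vertices of $V_\xi$ meets two components, so the spread is at most $s$. There are polynomially many constraints, and their list oracles are trivial to implement.
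\end{proof}

\subsection{Atoms}\label{sec:atoms}

Let $B\leq A$. We say that $B$ \emph{absorbs} $A$ if some term $t$ satisfies $t(B,\dots,B,A,B,\dots,B)\subseteq B$ for every position of $A$. We say that $B$ is \emph{projective} in $A$ if every term $t$ satisfies $t(A,\dots,A,B,A,\dots,A)\subseteq B$ for some position of $B$. In either case we call $B$ \emph{strong} in $A$.

Suppose that $B$ is projective but does not absorb $A$. Then this position is unique for every $t$. Indeed, given two such positions, we could put $x$ at one of them and $y$ at all other positions, and obtain a binary term witnessing absorption. Uniqueness implies that the position respects composition and depends only on the action of $t$ on $A$. So it defines a type carried by $A$, which we call the \emph{type of $B$ in $A$}.

We write $B\ll A$ if there is a chain $A=B_0\geq\dots\geq B_h=B$, with $h\geq0$, in which each member is strong in the previous one. An algebra is \emph{atomic} if it has no proper strong subalgebra. An \emph{atom} of $A$ is an atomic $B\ll A$. Every algebra has an atom.

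\begin{observation}\label{obs:atoms}
The following hold.
\begin{compactenum}[(a)]
\item The relation $\ll$ is preserved by nonempty preimages under homomorphisms, and by images under surjective homomorphisms. In particular, if $B\ll A$ meets $E\leq A$, then $B\cap E\ll E$.
\item If $B\ll A$, then the atoms of $B$ are exactly the atoms of $A$ that meet $B$.
\item A surjective homomorphism maps atoms onto atoms, and every atom of its image arises in this way.
\item If $A$ has a homomorphism onto an atomic algebra, and all fibers are atomic, then $A$ is atomic.
\end{compactenum}
\end{observation}

\begin{proof}
Part (a) holds for absorbing and for projective subalgebras directly by definition. For (b), an atom $M$ that meets $B$ satisfies $M\cap B\ll M$. So $M\subseteq B$, and $M\ll B$ by (a). The converse follows by joining chains. For (c), images of atomic algebras are atomic by (a), and an atom of the image is the image of any atom of its preimage. For (d), a strong subalgebra of $A$ has full image, so it meets every fiber, and so it contains every fiber.
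\end{proof}

We will use these facts without further reference. For terms $t$ and $u$, let $t*u$ be the term $t(u(\ldots),\dots,u(\ldots))$, where the copies of $u$ have disjoint variables.

\begin{lemma}\label{lem:trans}
If $B$ is atomic, then some term $t$ satisfies $t(B,\dots,B,b,B,\dots,B)=B$ for every $b\in B$ and every position of $b$.
\end{lemma}

\begin{proof}
Say that $t$ \emph{reaches $b'$ from} a nonempty set $X\subseteq B$ if $b'\in t(B,\dots,X,\dots,B)$ for every position of $X$. By idempotence, $t*u$ and $u*t$ then have the same property for every term $u$. So it is enough to reach each $b'$ from each $\{b\}$ by a separate term.

Suppose that this fails for $b,b'$, and take a maximal set $X\ni b$ from which no term reaches $b'$. Then $b'\notin X$. By maximality and the previous paragraph, a single term $u$ reaches $b'$ from $X\cup\{c\}$ for every $c\notin X$. A set satisfying the condition in the definition of projectivity is automatically a subalgebra. As $B$ is atomic, $X$ violates this condition for some term $t$. So for each position, $t(B,\dots,X,\dots,B)$ properly contains $X$. Then $u*t$ reaches $b'$ from $X$, a contradiction.
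\end{proof}

We view $P\leq S\times N$ as a bipartite graph, and write $P(x)$ and $P(X)$ for the neighborhoods of $x\in S$ and $X\subseteq S$. We call $P$ \emph{linked} if it is subdirect and connected. Its \emph{center} is $\{x\in S:P(x)=N\}$.

\begin{lemma}\label{lem:center}
If $P\leq S\times B$ is subdirect, $B$ is atomic, and the center $C$ is nonempty, then $C$ absorbs $S$.
\end{lemma}

\begin{proof}
The center is a subalgebra. Take $t$ from Lemma~\ref{lem:trans}, and let $x\in S$ and $b\in P(x)$. Every element of $t(C,\dots,x,\dots,C)$ is adjacent to all of $t(B,\dots,b,\dots,B)=B$.
\end{proof}

\begin{lemma}\label{lem:linked}
If $P\leq S\times N$ is linked, then every atom of $P$ is the product of an atom of $S$ and an atom of $N$.
\end{lemma}

\begin{proof}
First assume that $S$ and $N$ are atomic. We show that $P=S\times N$. Suppose that any $j\geq2$ elements of $N$ have a common neighbor, and fix $b_1,\dots,b_{j-1}\in N$. Consider the pairs $(x,y)$ such that $b_1,\dots,b_{j-1},x,y$ have a common neighbor. They form a reflexive subalgebra of $N^2$ with $b_1$ in its center. By Lemma~\ref{lem:center} the center is $N$, so any $j+1$ elements have a common neighbor. Thus, if any two elements have a common neighbor, then $P$ has a nonempty center, and Lemma~\ref{lem:center} gives $P=S\times N$.

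Let $\sigma\leq N^2$ be the relation of having a common neighbor. Composing it repeatedly with itself eventually gives $N^2$. If $\sigma\neq N^2$, we obtain a reflexive symmetric $\sigma'\neq N^2$ with $\sigma'\circ\sigma'=N^2$. This contradicts the previous paragraph, applied to $\sigma'$. Hence $\sigma=N^2$ and $P=S\times N$.

Now let $M$ be an atom of an arbitrary linked $P$. Its projections are atoms, so it suffices to prove that $M$ is connected. Here we call two pairs adjacent if they share a coordinate. Take a minimal connected $P'\ll P$ that contains $M$. If $P'\neq M$, then some proper strong subalgebra $P''$ of $P'$ contains $M$.

Suppose that $P''$ absorbs $P'$ by a term $t$, and let $x,y\in P''$. Start from $t(x,\dots,x)$ and move the arguments from $x$ to $y$, one at a time, along a path in $P'$. This gives a path in $P''$. So $P''$ is connected, which contradicts minimality.

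Suppose that $P''$ is projective in $P'$. Let $t$ be a term, $i$ a position witnessing projectivity for $t$, and $x_1,\dots,x_k\in P''$. Move all arguments to $x_i$ along paths in $P'$, keeping the $i$-th one fixed. This gives a path in $P''$ from $t(x_1,\dots,x_k)$ to $x_i$. So every component of $P''$ is a projective subalgebra of $P''$. The atom $M$ meets one of them and hence lies in it, which again contradicts minimality.
\end{proof}

\begin{corollary}\label{cor:center}
In the setting of Lemma~\ref{lem:center}, if $Y\leq S$ meets $C$, then all atoms of $Y$ lie in $C$.
\end{corollary}

\begin{proof}
The relation $P\cap(Y\times B)$ is linked. Every atom $M$ of $Y$ is the projection of an atom of this relation, which must be $M\times B$.
\end{proof}

\subsection{Generic tuples}

Let $1=\gamma_0\geq\gamma_1\geq\dots\geq\gamma_h=0$ be a chain of congruences of $S$. An element $a\in S$ is \emph{generic} for this chain if, for every $j\geq1$, the class $a/\gamma_j$ belongs to an atom of the algebra of $\gamma_j$-classes contained in $a/\gamma_{j-1}$. A generic element need not belong to an atom of $S$. The next lemma shows that, in linked relations, it behaves as if it did.

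\begin{lemma}\label{lem:generic}
Let $P\leq S\times N$ be linked, and let $a\in S$ be generic for some chain. Then
\begin{compactenum}[(a)]
\item every atom of $N$ that meets $P(a)$ is contained in $P(a)$,
\item every atom of $P(a)$ is an atom of $N$.
\end{compactenum}
\end{lemma}

\begin{proof}
(a) Let $B$ be such an atom, and let $S'\ll S$ be its neighborhood. Note that $a\in S'$. The relation $P\cap(S'\times B)\ll P$ contains an atom of $P$, so by Lemma~\ref{lem:linked} its center $C$ is nonempty. We show by induction that $Y_j=S'\cap a/\gamma_j$ meets $C$. This holds for $j=0$, and for $j=h$ it is the assertion.

We have $Y_{j-1}\ll a/\gamma_{j-1}$. The same holds modulo $\gamma_j$, so by genericity the class of $a$ lies in an atom of $Y_{j-1}/\gamma_j$. Hence some atom of $Y_{j-1}$ meets $a/\gamma_j$. By the inductive assumption and Corollary~\ref{cor:center}, this atom lies in $C$.

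(b) Put $N_j=P(a/\gamma_j)$. We show by induction that the atoms of $N_j$ are atoms of $N=N_0$. Let $P_j$ be the image of $P$ in $(S/\gamma_j)\times N$; it is linked. Let $M$ be the atom containing $a/\gamma_j$ in the definition of genericity, and put $N'=P_j(M)$. Then $N'\ll N_{j-1}$, so the atoms of $N'$ are atoms of $N$. Let $B$ be one of them.

The elements of $M$ with a neighbor in $B$ form a subalgebra $M'\ll M$, so $M'=M$. Every element of $M$ is generic in $S/\gamma_j$ for the induced chain. By (a) we get $M\times B\subseteq P_j$. Thus $C=\{x\in N':M\times\{x\}\subseteq P_j\}$ is nonempty, and $C\subseteq N_j\subseteq N'$. Apply Corollary~\ref{cor:center} and Lemma~\ref{lem:center} to $P_j\cap(M\times N')$ with the two sides exchanged. The atoms of $N_j$ lie in $C$, and $C$ absorbs $N'$. So they are atoms of $C$, hence of $N'$, and hence of $N$.
\end{proof}

From now on, we fix a maximal chain of congruences in each sort. A \emph{precision} $\kappa$ selects a member $\kappa_v$ of the chain of $A_v$ for every variable $v$. Precisions are ordered coordinatewise, so larger means coarser. For $R\subseteq\prod_vA_v$, let $R/\kappa$ be its image in $\prod_vA_v/\kappa_v$. We use the same notation for images of tuples. A tuple of this product is \emph{generic} if each of its coordinates is generic for the induced chain.

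If $\kappa_v\neq1$, let $\kappa^v$ be obtained from $\kappa$ by moving $\kappa_v$ one step up its chain. For a tuple $c$ at precision $\kappa$, put $c^v=c/\kappa^v$. We say that $v$ is \emph{determined} in $R/\kappa$ if the map $R/\kappa\to R/\kappa^v$ is injective.

For a tuple $a$ at precision $\kappa^v$, let $N(a,v)$ be the algebra of $\kappa_v$-classes contained in $a_v$. It is a class of a minimal nonzero congruence of $A_v/\kappa_v$. For $x\in N(a,v)$, let $a[x]$ be the tuple at precision $\kappa$ obtained by replacing $a_v$ by $x$. If $a$ is generic, then $a[x]$ is generic exactly when $x$ lies in an atom of $N(a,v)$.

\begin{lemma}\label{lem:fiber}
Let $R\leq\prod_vA_v$ be subdirect and let $a\in R/\kappa^v$ be generic. Put $N=N(a,v)$ and $\Phi=\{x\in N:a[x]\in R/\kappa\}$.
\begin{compactenum}[(a)]
\item If $v$ is not determined in $R/\kappa$, then every atom of $N$ that meets $\Phi$ lies in $\Phi$, and every atom of $\Phi$ is an atom of $N$.
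\item If $x\in\Phi$ lies in an atom of $N$, then it lies in an atom of $\Phi$.
\item The set $\Phi$ meets an atom of $N$.
\end{compactenum}
\end{lemma}

\begin{proof}
Part (b) is trivial if $v$ is determined, and follows from (a) otherwise. We prove (a), assuming by induction that (b) holds for all coarser precisions and all variables.

Let $S=\{a'\in R/\kappa^v:a'_v=a_v\}$, and let $P\leq S\times N$ consist of the pairs $(a',x)$ with $a'[x]\in R/\kappa$. It is subdirect because $R$ is. Consider all pairs of $v$-coordinates of two tuples of $R/\kappa$ with the same image in $R/\kappa^v$. Their transitive closure is a nonzero congruence contained in $\kappa^v_v/\kappa_v$. By minimality the two congruences are equal, so $P$ is linked.

Choose precisions $\lambda_0>\dots>\lambda_h=\kappa^v$ that differ by single steps, where $\lambda_0$ equals $\kappa^v$ at $v$ and $1$ elsewhere. The kernels of the maps $S\to R/\lambda_j$ form a chain of congruences of $S$ from $1$ to $0$. The classes of the $j$-th kernel inside the previous class of $a$ correspond to the extensions of $a/\lambda_{j-1}$ in $R/\lambda_j$. So by (b) for $\lambda_j$, the element $a$ is generic in $S$ for this chain. Lemma~\ref{lem:generic} now gives (a).

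Part (c) follows from (a) unless $v$ is determined. In that case $\Phi=\{x\}$ for some $x$. Coarsen the other coordinates as long as $v$ stays determined; this does not change $\Phi$. Some $u\neq v$ still has $\kappa_u\neq1$, since otherwise $R/\kappa\cong A_v/\kappa_v$ and $v$ would not be determined. Moreover, $v$ is not determined in $R/\kappa^u$.

Let $Y$ be the set of tuples $a'\in R/\kappa^v$ with $(a')^u=a^u$, and let $\Phi'=\{y\in N:a^u[y]\in R/\kappa^u\}$. Map each $a'\in Y$ to the $v$-coordinate of its unique extension in $R/\kappa$. This is a homomorphism from $Y$ onto $\Phi'$. By (b) for the variable $u$, the tuple $a$ lies in an atom of $Y$. So $x$ lies in an atom of $\Phi'$, which is an atom of $N$ by (a).
\end{proof}

Let $c$ be a generic tuple at precision $\kappa$, and let $\Lambda$ be a set of variables $v$ with $\kappa_v\neq1$. For $v\in\Lambda$, let $B_v(c)$ be the atom of $N(c^v,v)$ that contains $c_v$. Define
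\[
\Bx(c,\Lambda)=\{x: x_v\in B_v(c)\text{ for }v\in\Lambda,\text{ and }x_v=c_v\text{ for }v\notin\Lambda\}.
\]
All tuples of this box are generic.

\begin{lemma}\label{lem:box}
Let $R$ be subdirect, and suppose that $D=R/\kappa\cap\Bx(c,\Lambda)$ is nonempty. Then $D$ is atomic, and for every $v\in\Lambda$ it maps onto $D'=R/\kappa^v\cap\Bx(c^v,\Lambda\setminus\{v\})$.
\end{lemma}

\begin{proof}
We use induction on $|\Lambda|$; the case $\Lambda=\emptyset$ is trivial. The set $D'$ is nonempty, hence atomic. Let $D^+$ be its preimage in $R/\kappa$. Then $D$ is the preimage in $D^+$ of $B_v(c)\ll N(c^v,v)$, so $D\ll D^+$. Its image $D''$ satisfies $D''\ll D'$, and therefore $D''=D'$. The fibers of $D\to D'$ are singletons if $v$ is determined. Otherwise they are copies of $B_v(c)$, by Lemma~\ref{lem:fiber}~(a). In both cases $D$ is atomic.
\end{proof}

\subsection{Obstructions}

We will refine a generic tuple one coordinate at a time, choosing first an atom and then an element of it. We examine what can obstruct each of these two choices.

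\paragraph{Choosing an atom.}
If $t$ witnesses an absorption, then so do $t*u$ and $u*t$. Hence a single term $t_0$ witnesses all absorptions between sorts. Let $k_0$ be its arity, and put $\ell=\max(k_0,s)$. Given a generic $a\in R/\kappa^v$, we say that $R$ \emph{blocks} an atom $B$ of $N(a,v)$ if $a[b]\notin R/\kappa$ for all $b\in B$.

\begin{lemma}\label{lem:local}
Let $R$ be subdirect with spread at most $s$. If $R$ blocks $B$, then $\pr_UR$ blocks $B$ for some set $U\ni v$ of at most $\ell$ variables.
\end{lemma}

\begin{proof}
Choose a coarsest precision $\lambda\geq\kappa$ with $\lambda_v=\kappa_v$ such that $a[b]/\lambda\notin R/\lambda$ for all $b\in B$. Let $U=\{u:\lambda_u\neq1\}$. Then $\pr_UR$ blocks $B$, and we have to bound $|U|$.

Fix $b\in B$ and put $c=a[b]/\lambda$. For $u\in U$ write $N_u=N(c^u,u)$ and $B_u=B_u(c)$. We view $R/\lambda$ as a relation on $U$. It misses $\prod_uB_u$. Otherwise, repeated use of Lemma~\ref{lem:box} is not even needed: one application to $\Bx(c,U)$ would extend $c^v\in R/\lambda^v$ by an element of $B$. On the other hand, for every $u\in U$ the relation has a tuple in $N_u\times\prod_{w\neq u}B_w$. For $u=v$ this holds because $c^v\in R/\lambda^v$, and for $u\neq v$ by the choice of $\lambda$.

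For each $u$ fix a strictly decreasing chain witnessing $B_u\ll N_u$. Choose members $E_u$ of these chains such that $R/\lambda$ misses $\prod_uE_u$, and such that this product is maximal. By the previous paragraph $E_u\neq N_u$, so $E_u$ is strong in the preceding member $E_u^+$. By maximality there is a tuple
\[
z^u\in R/\lambda\cap\Bigl(E_u^+\times\prod_{w\neq u}E_w\Bigr).
\]

\noindent\textbf{Case 1:} every $E_u$ absorbs $E_u^+$. If $|U|\geq k_0$, apply $t_0$ to the tuples $z^u$ for $k_0$ different variables $u$. In each coordinate $w$, at most one argument is outside $E_w$. So the result lies in $\prod_uE_u$, a contradiction. This is the argument on essential relations from~\cite{BKaz}.

\noindent\textbf{Case 2:} some $E_u$ does not absorb $E_u^+$. Then it is projective, of some type $\xi$. Let $w\neq u$ and let $t$ be any term. Apply $t$ to $z^w$ at position $\xi(t)$ and to $z^u$ at all other positions. The result lies in $E_{w'}$ at every coordinate $w'\neq w$, including $u$. So its $w$-coordinate is outside $E_w$, although in that coordinate all arguments except the one at position $\xi(t)$ lie in $E_w$. As $t$ was arbitrary, $E_w$ does not absorb $E_w^+$. It is therefore projective, and its position for $t$ can only be $\xi(t)$. Thus all the subalgebras $E_w$ have type $\xi$, and all sorts $A_w$ with $w\in U$ carry $\xi$.

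If $|U|>s$, there are $w,w'\in U$ and a mixer preserving $R$ with $\xi(f_w)=1$ and $\xi(f_{w'})=2$. Apply it to the pair $(z^{w'},z^w)$. At $w$ the first argument lies in $E_w$, and at $w'$ the second argument lies in $E_{w'}$. At any other coordinate both arguments lie in the chosen subalgebra. So the result lies in $\prod_uE_u$, a contradiction.
\end{proof}

\paragraph{Choosing an element.}
Fix a sort $A$ with at least two elements. Let $\mu$ be the last nonzero congruence of its chain, and let $\Delta$ be the diagonal of $A^2$. Let $\rho\subseteq\mu$ be the subalgebra of $A^2$ generated by $\Delta$ and all sets $B\times B$, where $B$ is an atom of a $\mu$-class. It is symmetric, and
\begin{equation}\label{eq:rho}
\text{every $\rho'\leq A^2$ with $\Delta\subsetneq\rho'\subseteq\mu$ contains $\rho$.}
\end{equation}
Indeed, the equivalence relation generated by $\rho'$ is a congruence, so it is $\mu$. Hence $\rho'\cap N^2$ is linked for every $\mu$-class $N$. For an atom $B$ of $N$, the nonempty set $\rho'\cap B^2\ll\rho'\cap N^2$ contains an atom. By Lemma~\ref{lem:linked} this atom is $B\times B$.

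A congruence \emph{saturates} a set if the set is a union of its classes. This property is preserved by joins. If $\rho\neq\Delta$, let $\theta$ be the largest congruence of the algebra $\rho$ that saturates $\Delta$, and define a congruence of $A$ by
\[
\zeta=\{(x,y):(x,x)\mathrel\theta(y,y)\}.
\]
If $\rho=\Delta$, put $\zeta=0$. We call $A$ \emph{central} if $\zeta=1$. A subset of $A^2$ is \emph{aligned} if its image in $(A/\zeta)^2$ is the graph of a permutation of $A/\zeta$.

\begin{lemma}\label{lem:bridge}
Let $R$ be subdirect, and let $u\neq v$ be variables with $A_u=A_v=A$ and $\lambda_u=\lambda_v=0$. Let $c\notin R/\lambda$ be a generic tuple at precision $\lambda$. If $R/\lambda$ meets $\Bx(c,\{v\})$ and $c^u\in R/\lambda^u$, then $\pr_{\{u,v\}}R$ is aligned.
\end{lemma}

\begin{proof}
Take $c'\in R/\lambda\cap\Bx(c,\{v\})$. By Lemma~\ref{lem:box} for $\Bx(c,\{u,v\})$, the tuple $c^u$ extends to some $c''\in R/\lambda\cap\Bx(c,\{u\})$. Both $c'$ and $c''$ differ from $c$, so in particular $\rho\neq\Delta$. Both $u$ and $v$ are determined in $R/\lambda$, as otherwise Lemma~\ref{lem:fiber}~(a) would give $c\in R/\lambda$.

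Let $\Omega\leq\mu\times\mu$ consist of those elements that have the form $((x_u,y_u),(x_v,y_v))$, where $x,y\in R/\lambda$ agree outside $\{u,v\}$. Since $u$ and $v$ are determined, one of the two pairs lies in $\Delta$ if and only if the other does. Let $\Omega_0=\Omega\cap(\Delta\times\Delta)$. The tuples $c',c''$ show that $\Omega_0\neq\Omega$.

Take a minimal subalgebra $\Omega'$ with $\Omega_0\subsetneq\Omega'\subseteq\Omega$. Each of its two projections properly contains $\Delta$, and so contains $\rho$ by~\eqref{eq:rho}. The preimage of $\rho$ properly contains $\Omega_0$, so by minimality both projections equal $\rho$.

Under either projection $\Omega'\to\rho$, the preimage of $\Delta$ is $\Omega_0$. Hence the largest congruence of $\Omega'$ that saturates $\Omega_0$ contains both kernels, and it is the preimage of $\theta$ under either projection. Restricting it to $\Omega_0$, we see that $x_u\mathrel\zeta y_u$ if and only if $x_v\mathrel\zeta y_v$, for all $x,y\in R$. As $R$ is subdirect, the lemma follows.
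\end{proof}

For central $A$ this lemma says nothing. In that case the differences within $\mu$-classes are linear.

\begin{lemma}\label{lem:central}
If $A$ is central, then $\rho=\mu$. Moreover, $Z=\rho/\theta$ has the structure of an abelian group with zero $\Delta$, on which some term $\mal(x,y,z)$ acts as $x-y+z$.
\end{lemma}

\begin{proof}
Here $\Delta$ is a single $\theta$-class, which we call $0$. By~\eqref{eq:rho}, the only subalgebra of $Z$ that properly contains $\{0\}$ is $Z$. Since $\rho\neq\Delta$, some $\mu$-class has an atom $B$ with $|B|\geq2$.

For $b\in B$, consider the homomorphism $h_b\colon B\to Z$ given by $h_b(y)=(b,y)/\theta$. We show that it is injective. Suppose that $h_b(y)=h_b(y')$. Take $t$ from Lemma~\ref{lem:trans}, fix a position, and choose the other arguments in $B$ so that $t(\ldots,y,\ldots)=b$. As $h_b^{-1}(0)=\{b\}$, also $t(\ldots,y',\ldots)=b$. So $t$, applied to $(y,y')$ at this position and to certain diagonal pairs elsewhere, gives an element of $\Delta$. All diagonal pairs are $\theta$-related, so the same holds for arbitrary diagonal pairs. Thus replacing $y$ by $y'$ at any position never changes the value of $t$, and $y=t(y,\dots,y)=t(y',\dots,y')=y'$.

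If $b\in B'\leq B$ and $|B'|\geq2$, then $h_b(B')=Z$, and so $B'=B$. Hence $B\cong Z$, and all proper subalgebras of $B$ are singletons. In particular, $B$ has no congruences other than $0$ and $1$.

Next, every $E\leq B^q$ is atomic, by induction on $q$. Let $E'$ be its projection to the first $q-1$ coordinates. Either $E\cong E'$, or some element of $E'$ has two extensions. In the latter case it has all of $B$ as extensions, so $E\leq E'\times B$ is linked. Then $E=E'\times B$ by Lemma~\ref{lem:linked}, and this algebra is atomic.

In particular, the algebra $E\leq B^{B\times B}$ of actions of binary terms on $B$ is atomic. The pairs $(t(x,y,y),t(y,y,x))$, for ternary terms $t$, form a subalgebra of $E^2$ that contains $E\times\{y\}$ and $\{y\}\times E$. It is linked, so it contains $(x,x)$. We obtain a term with $\mal(x,y,y)=\mal(y,y,x)=x$ on $B$. The diagonal of $B^2$ is a class of the restriction of $\theta$. It is a classical fact that in an algebra with these two properties, $\mal$ is $x-y+z$ for an abelian group, whose zero can be chosen freely~\cite[Chapter~5]{FM}. This gives the group on $Z$.

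Finally, let $(x,y),(y,z)\in\rho$. The pair $(\mal(x,y,y),x)=\mal((x,x),(y,x),(y,x))$ has class $0$, so $\mal(x,y,y)=x$. Similarly $(\mal(y,y,z),z)=\mal((y,z),(y,z),(z,z))$ has class $0$. Therefore $(x,z)=\mal((x,y),(y,y),(y,z))\in\rho$. So $\rho$ is a nonzero congruence contained in $\mu$, and $\rho=\mu$.
\end{proof}

\subsection{Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Order the isomorphism classes of sorts by nondecreasing size. We use induction on the last sort $A$ that occurs in the instance. If $|A|=1$, one call to each oracle suffices. Otherwise, call an instance \emph{lower} if all its sorts precede $A$. Below, polynomial means polynomial in $m+(n+1)^s$. We may solve polynomially many lower instances, each with polynomially many constraints, and we may also use such computations as oracles. The depth of the induction depends only on $H$, so the total time remains polynomial.

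Let $W$ be the set of variables of sort $A$. Let $\pi$ be the precision that is $\mu$ on $W$ and $0$ elsewhere. Taking an instance modulo $\pi$ gives a lower instance.

\paragraph{The central case.}
Let $\cR$ consist of all $(x^1,\dots,x^m)\in R_1\times\dots\times R_m$ with $x^1/\pi=\dots=x^m/\pi$. This is an invariant relation with $mn$ coordinates. We have a list oracle for it: restrict every $R_i$ to its lists, take the images modulo $\pi$, and solve the resulting lower instance. If $\cR=\emptyset$, we reject. Otherwise Lemma~\ref{lem:central} gives a homomorphism
\[
\psi\colon\cR\to Z^{W\times[m]},\qquad \psi(x^1,\dots,x^m)=\bigl((x^1_v,x^i_v)/\theta\bigr)_{v,i}.
\]
The instance has a solution if and only if $0\in\psi(\cR)$. The image of every subalgebra of $\cR$ is closed under $x-y+z$, so it is a coset. We compute generators of the coset $\psi(\cR)$, in the spirit of the compact representations of Bulatov and Dalmau~\cite{BD}.

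Put $\cR_0=\cR$. For $j=1,\dots,mn$, compute the projection $D$ of $\cR_{j-1}$ to the $j$-th coordinate. For every $d\in D$, find an element $z^{j,d}$ of the fiber of $\cR_{j-1}$ over $d$, by fixing coordinates one at a time. The image of this fiber under $\psi$ is a coset of a subgroup $G_d$.

For $d,e\in D$, the map $z\mapsto\mal(z,z^{j,e},z^{j,e})$ sends the fiber over $d$ into the fiber over $\mal(d,e,e)$. The map $z\mapsto\mal(z^{j,d},z^{j,e},z)$ sends the fiber over $e$ into the same fiber. Both act as translations on the values of $\psi$, so $G_{\mal(d,e,e)}\supseteq G_d+G_e$. Combining all elements of $D$ by the operation $(d,e)\mapsto\mal(d,e,e)$, we obtain $d_j\in D$ with $G_{d_j}\supseteq G_d$ for all $d\in D$. This does not require knowing the subgroups. Let $\cR_j$ be the fiber over $d_j$.

Now $\psi(\cR_{j-1})$ is the smallest coset that contains $\psi(\cR_j)$ and the elements $\psi(z^{j,d})$. The last algebra $\cR_{mn}$ consists of one of the computed elements. So $\psi(\cR)$ is the smallest coset that contains all the $O(mn)$ elements $\psi(z^{j,d})$. We test whether it contains $0$ by solving a system of linear equations over the fixed finite abelian group $Z$.

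\paragraph{The non-central case.}
Put $q=|A|\cdot\ell$. For every nonempty set $U$ of at most $q$ variables we add a constraint $X_U\subseteq\prod_{v\in U}A_v$, stored as an explicit \emph{table}. Initially the tables are full. Their total size is polynomial, since $q=O(s)$. From now on, the tables count as constraints.

Join distinct $u,v\in W$ if $X_{\{u,v\}}$ is aligned, and call the components of this graph \emph{strands}. For a strand $Q$, let $\pi_Q$ be the precision that is $\mu$ on $W\setminus Q$ and $0$ elsewhere. Define subsets of $\prod_vA_v$ by
\begin{align*}
T_Q&=\{x: x/\pi_Q\in R/\pi_Q\text{ for every constraint }R\},\\
T&=\{x: x/\pi\in T_Q/\pi\text{ for every strand }Q\}.
\end{align*}
These relations are invariant and contain every solution.

We have a list oracle for $T_Q$. In a tuple of $T_Q$, the $\zeta$-class of one variable of $Q$ determines the $\zeta$-classes of all the others, and we try each of the at most $|A|$ possibilities. Since $\zeta\neq1$, each possibility restricts the variables of $Q$ to proper subalgebras of $A$. The other variables of $W$ are taken modulo $\mu$, so we get a lower instance. In turn, a list oracle for $T$ is obtained by solving lower instances with the constraints $T_Q/\pi$.

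To \emph{tighten with} a relation $P$ is to replace every table $X_U$ by $X_U\cap\pr_UP$. This takes polynomially many calls to a list oracle for $P$. We tighten with every constraint, with every $T_Q$, and with $T$. If a table becomes empty, we reject. If $X_{\{v\}}$ becomes smaller than $A_v$, we make it the new sort of $v$ and restrict all constraints accordingly. After each change we recompute $W$, the strands and the derived relations, and start again. If $W$ becomes empty, the instance is lower, and we solve it.

These steps preserve the set of solutions and the bound on the spread. Every change removes an entry from a table, so there are polynomially many changes. When no further change is possible, we accept. It remains to justify this answer.

\begin{claim}
If all tables are nonempty and no tightening changes them, then the instance has a solution.
\end{claim}
\begin{inproof}
Let $\cP$ consist of all constraints and all relations $T_Q$. For every $P\in\cP\cup\{T\}$ and every table we have $X_U\subseteq\pr_UP$. Since $X_{\{v\}}=A_v$, all these relations are subdirect. Starting from the coarsest precision and applying Lemma~\ref{lem:fiber}~(c) repeatedly, we obtain a generic tuple in $T/\pi$. It belongs to $P/\pi$ for every $P\in\cP$.

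We now refine the variables of $W$ from $\mu$ to $0$, one at a time. We keep the tuple generic, and in the image of every $P\in\cP$. At the end it is a solution. So let $v\in W$, let $\kappa\leq\pi$ have $\kappa_v=0$, and let $a$ be a generic tuple that belongs to $P/\kappa^v$ for all $P\in\cP$.

Suppose that every atom $B$ of $N(a,v)$ is blocked by some $P\in\cP$. By Lemma~\ref{lem:local}, it is blocked by $\pr_{U_B}P$ for a set $U_B$ of at most $\ell$ variables. Hence it is blocked by $X_{U_B}$. Distinct atoms are disjoint, so the union $U$ of the sets $U_B$ has at most $q$ elements. Tightening with $X_{U_B}$ changes nothing, so $\pr_{U_B}X_U\subseteq X_{U_B}$. Thus $X_U\in\cP$ blocks every atom, which contradicts Lemma~\ref{lem:fiber}~(c).

So some atom $B$ is blocked by no member of $\cP$. Let $Q$ be the strand of $v$, and choose $b\in B$ such that $c=a[b]$ lies in $T_Q/\kappa$. The tuple $c$ is generic. It lies in $T_{Q'}/\kappa$ for every other strand $Q'$, because membership in $T_{Q'}$ depends on the $v$-coordinate only through its $\mu$-class.

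Suppose that $c\notin R/\kappa$ for some constraint $R$. Choose a coarsest $\lambda\geq\kappa$ with $c/\lambda\notin R/\lambda$. We have $\lambda_v=0$, since $a\in R/\kappa^v$. We cannot have $\lambda\geq\pi_Q$, since then $c/\lambda\in T_Q/\lambda\subseteq R/\lambda$. So $\lambda_u=0$ for some $u\in W\setminus Q$. By the choice of $\lambda$, we have $c/\lambda^u\in R/\lambda^u$. Since $R$ does not block $B$, the relation $R/\lambda$ meets $\Bx(c/\lambda,\{v\})$. By Lemma~\ref{lem:bridge}, $\pr_{\{u,v\}}R$ is aligned. Its subdirect subset $X_{\{u,v\}}$ is then aligned too. Hence $u\in Q$, a contradiction.
\end{inproof}

This completes the induction.
\end{proof}

\section{Consequences for string graphs and $P_t$-free graphs}

For string graphs, Theorem~\ref{thm:main} gives the following.

\begin{corollary}
Let $H$ be a graph or a digraph, possibly with colored edges, whose core has no crossing. Then \Hom{H} can be solved in time $2^{O(n^{3/4}\log n)}$ in string graphs, without a representation. \qed
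\end{corollary}

The theorem also shows that $P_t$-free graphs are the hardest of the induced-minor-free classes, as far as the existence of subexponential algorithms is concerned. Moreover, any subexponential bound for all of them improves to a polynomial saving in the exponent.

\begin{corollary}\label{cor:equiv}
Assume the ETH. For every structure $H$, the following are equivalent.
\begin{compactenum}[(a)]
\item The core of $H$ has no crossing.
\item There is $\varepsilon>0$ such that \Hom{H} can be solved in time $2^{O(n^{1-\varepsilon})}$ on every class that excludes an induced minor.
\item For every $t$, \Hom{H} can be solved in time $2^{o(n)}$ on $P_t$-free graphs. \qed
\end{compactenum}
\end{corollary}

Both corollaries cover list homomorphisms and precoloring extension. It suffices to add to $H$ all unary relations, or all singletons, respectively. The resulting structure is a core. In particular, Corollary~\ref{cor:equiv} extends the boundary between subexponential and exponential time found in~\cite{OR21} from list homomorphisms of undirected graphs to those of arbitrary structures.

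\section{Further research directions}

The first question is whether the component size in Theorem~\ref{thm:islands} can be replaced by the treewidth of $G[V_\xi]$. For binary relations, this would improve the exponent $3/4$ to $2/3$, the value obtained in~\cite{OR20} for weighted homomorphisms. One may also ask whether targets without crossings have quasi-polynomial algorithms in $P_t$-free graphs, as they do in the undirected list case~\cite{OR21}.

Second, the dichotomy for string graphs alone remains open. By Theorem~\ref{thm:main}, only targets with a crossing can be exponentially hard there. What is missing is an understanding of which invariant relations have gadgets that can be drawn with curves.

Finally, it would be interesting to find the analogue of a crossing for valued constraint languages. This would put Theorem~\ref{thm:main} and the weighted dichotomy of~\cite{OR20} into a single statement.

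\end{document}
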